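\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,enumitem,a4wide}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\setenumerate[0]{label=(\roman*)}

\DeclareMathOperator{\Quot}{\mathsf{Quot}}
\DeclareMathOperator{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Ho}{\mathsf H}
\DeclareMathOperator{\Sym}{\mathsf{Sym}}
\DeclareMathOperator{\Ind}{\mathsf{Ind}}
\DeclareMathOperator{\FM}{\mathsf{FM}}
\DeclareMathOperator{\pr}{\mathsf{pr}}
\DeclareMathOperator{\id}{\mathsf{id}}
\DeclareMathOperator{\sgn}{\mathsf{sgn}}
\DeclareMathOperator{\supp}{\mathsf{supp}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\sEnd}{\mathcal{E}\mathit{nd}}
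\newcommand{\taut}{^{\llbracket d\rrbracket}}
\newcommand{\D}{\mathsf D}
\newcommand{\bD}{\overline{\mathsf D}}
\newcommand{\M}{\mathsf M}
\newcommand{\sa}{\mathsf a}
\newcommand{\sC}{\mathsf C}
\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\sym}{\mathfrak S}
\newcommand{\reg}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[A McKay Correspondence for Punctual Quot Schemes]{A Derived McKay Correspondence for Punctual Quot Schemes of Curves}
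\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the derived category of a punctual Quot scheme of a smooth projective curve by equivariant sheaves on the cartesian powers of the curve. For a vector bundle of rank $r$, the Quot schemes of all lengths together form a full semi-orthogonal decomposition of one explicit equivariant category. The Quot scheme of length $d$ is derived equivalent to the part cut out by the Young diagrams with exactly $d$ rows and at most $r$ columns. As applications, we obtain a symmetric monoidal structure which categorifies the commuting operators of Marian and Negu\c{t}, and a relative tilting bundle with an explicit endomorphism algebra. In rank two, we embed the derived category of the Quot scheme into that of the Hilbert scheme of points on the associated ruled surface, compatibly with tautological bundles.
\end{abstract}

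\maketitle

\section{Introduction}

Let $E$ be a vector bundle of rank $r\ge 1$ on a smooth projective curve $C$ over $\IC$. The quotients $E\twoheadrightarrow Q$ of length $d$ form a smooth projective variety $\Quot_d=\Quot_d(E)$ of dimension $rd$, which maps to the symmetric power by the Quot--Chow morphism $\mu\colon \Quot_d\to C^{(d)}$. A vector bundle $F$ on $C$ induces a \emph{tautological bundle} $F\taut$ on $\Quot_d$ with fibres $\Ho^0(F\otimes Q)$. Extending a question of Oprea and Sinha \cite{OS}, Krug \cite{Kr23} conjectured that
\begin{equation}\label{eq:conj}
\Ext^*\bigl(\wedge^kF\taut,\wedge^\ell L\taut\bigr)\cong S^k\Ext^*(F,L)\otimes\wedge^{\ell-k}\Ho^*(E\otimes L)\otimes S^{d-\ell}\Ho^*(\reg_C)\,,
\end{equation}
summand by summand, whenever $L$ is a line bundle and $F$ is a direct sum of fewer than $r$ line bundles. After partial results in \cite{MOS,Kr23}, this was proved by Marian and Negu\c{t} \cite{MN24}. For $C=\IP^1$, more general Schur functors are treated in \cite{GLS}.

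It is pointed out in \cite{OS,MOS,Kr23,MN24} that such formulas closely resemble those on the Hilbert scheme $X^{[d]}$ of points on a \emph{surface}. There they have a common source, the derived McKay correspondence
\begin{equation}\label{eq:BKR}
\D(X^{[d]})\cong\D_{\sym_d}(X^d)
\end{equation}
of Bridgeland--King--Reid \cite{BKR} and Haiman \cite{Hai}; see \cite{Sca,Kr18}. No counterpart of \eqref{eq:BKR} has been available for Quot schemes, and \cite[Sect.\ 4]{Kr23} uses the pull-back to a variety of flags as a substitute. The main structural result so far is the semi-orthogonal decomposition
\begin{equation}\label{eq:Toda}
\D(\Quot_d)=\bigl\langle\,\D(C^{(d_1)}\times\dots\times C^{(d_r)})\ :\ d_1+\dots+d_r=d\,\bigr\rangle
\end{equation}
of Toda \cite{Tod}, of which \cite{MN24} gives a second construction. It lists the pieces of the category without saying how they are glued. In this paper, we prove a McKay correspondence which describes the whole category, for every $C$, $E$, and $d$.

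\subsection*{Summary of results}
An \emph{$E$-module} is a sequence $M=(M_n)_{n\ge0}$ of $\sym_n$-equivariant coherent sheaves $M_n$ on $C^n$, together with $\sym_n$-equivariant maps
\[
M_n\boxtimes E\to M_{n+1}
\]
such that the compositions $M_n\boxtimes E\boxtimes E\to M_{n+2}$ are $\sym_n\times\sym_2$-equivariant. For example, a quotient $E\twoheadrightarrow Q$ gives the $E$-module $\Sym(Q):=(Q^{\boxtimes n})_{n\ge0}$. Let $\M$ be the abelian category of $E$-modules with $M_n=0$ for $n\gg0$.

For a Young diagram $\lambda$ with $n$ boxes, let $M_\lambda\in\Coh(C^{(n)})$ be the multiplicity sheaf of the corresponding irreducible $\sym_n$-representation in the push-forward of $M_n$. We call $\lambda$ \emph{narrow} if it has at most $r$ columns. For $d\ge-1$, we have the Serre subcategory
\[
\M_d:=\bigl\{M\in\M\mid M_\lambda=0\text{ for every narrow $\lambda$ with more than $d$ rows}\bigr\}\,.
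\]
So $\M_{-1}$ consists of the modules in which no narrow diagram occurs. The box powers of the universal quotient define Fourier--Mukai functors $\Phi_d\colon\D(\Quot_d)\to\D^b(\M/\M_{-1})$, which send the skyscraper sheaf of $[E\twoheadrightarrow Q]$ to a truncation of $\Sym(Q)$; see Section \ref{subsect:FM}. The next two theorems are our main results.

\begin{theorem}[Theorem \ref{thm:sod}]\label{thm:mainsod}
The functors $\Phi_d$ are fully faithful, and their images form a semi-orthogonal decomposition
\[
\D^b(\M/\M_{-1})=\bigl\langle\,\dots,\D(\Quot_2),\D(\Quot_1),\D(\Quot_0)\,\bigr\rangle\,.
\]
The components of length at most $d$ generate exactly the complexes with cohomology in $\M_d/\M_{-1}$.
\end{theorem}

\begin{theorem}[Theorem \ref{thm:McKay}]\label{thm:mainMcKay}
For every $d\ge1$, there is an equivalence
\[
\D(\Quot_d)\cong\D^b(\M_d/\M_{d-1})\,.
\]
If $F$ is any vector bundle of rank $r-1$ on $C$, then $\cT=\wedge^\bullet F\taut$ is a tilting bundle relative to $\mu$, and $\M_d/\M_{d-1}$ is equivalent to the category of coherent modules over $\cA=\mu_*\sEnd(\cT)$. The bundle $\cT$ restricts to a tilting bundle on every fibre of $\mu$.
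\end{theorem}

For $d=1$, this is Beilinson's description of $\D(\IP(E))$. The fibres of $\mu$ include the Schubert varieties of sublattices of colength $d$ in the affine Grassmannian of $\GL_r$, which are singular for $r,d\ge2$.

The equivariant side has a tensor product, given by induction of box products. It gives an addition on the derived categories of the Quot schemes, although the direct sum of two quotients of $E$ need not be a quotient of $E$. Consider the nested Quot scheme with its projections $f$ to $\Quot_d$ and $p=(p_1,p_2)$ to $C\times\Quot_{d-1}$. The map $p$ is a $\IP^{r-1}$-bundle. For $\cG:=\Omega_p(1)$, $0\le k<r$, and $A\in\D(C)$, we have the \emph{Hecke functors}
\begin{equation}\label{eq:Hecke}
\sa_k(A):=Rf_*\bigl(\wedge^k\cG\otimes p_1^*A\otimes p_2^*(-)\bigr)\colon\D(\Quot_{d-1})\to\D(\Quot_d)\,.
\end{equation}

\begin{theorem}[Theorem \ref{thm:monoidal}]\label{thm:mainmonoidal}
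There are functors $\star\colon\D(\Quot_a)\times\D(\Quot_b)\to\D(\Quot_{a+b})$, exact in each variable, which make $\bigoplus_d\D(\Quot_d)$ symmetric monoidal and extend the direct sum of quotients. Each $\sa_k(A)$ is the $\star$-product with an object of $\D(\Quot_1)$. In particular, the functors $\sa_k(A)$ all commute with each other.
\end{theorem}

Marian and Negu\c{t} \cite{MN23} proved that the operators on cohomology defined by $c_k(\cG)$ in place of $\wedge^k\cG$ commute, and they used them as analogues of Nakajima's operators. We find that $\sa_k(A)$ corresponds to adding a cluster of $r-k$ coinciding points, which is the construction underlying the categorical Nakajima operators of \cite{Kr19}.

Finally, we return to the resemblance to Hilbert schemes. Let $r\ge2$, let $p\colon X=\IP(E)\to C$ be the projection, and let $\varrho\colon X^d\to C^{(d)}$ be the induced map. For a vector bundle $G$ on $C$, we set $G(1):=p^*G\otimes\reg_X(1)$ and consider the equivariant bundle $\sC(G):=\bigoplus_{j=1}^d\pr_j^*G(1)$ on $X^d$.

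\begin{theorem}[Proposition \ref{prop:algebra} \& Theorem \ref{thm:Pi}]\label{thm:mainPi}
The algebra $\cA$ is the $\reg_{C^{(d)}}$-subalgebra of $\varrho_*^{\sym_d}\sEnd(\wedge^\bullet\sC(F))$ generated by the local sections of $\sEnd(F)$, acting as derivations, and those of $E\otimes F$, acting by wedge product. This inclusion induces a functor $\Pi\colon\D(\Quot_d)\to\D_{\sym_d}(X^d)$ with the following properties.
\begin{enumerate}
\item $\Pi(\wedge^\ell G\taut)\cong\wedge^\ell\sC(G)$ for every vector bundle $G$ of rank less than $r$.
\item $\Ext^*(\cF,\wedge^\ell L\taut)\cong\Ext^*_{\sym_d}(\Pi\cF,\wedge^\ell\sC(L))$ for every $\cF\in\D(\Quot_d)$ and every line bundle $L$.
\item If $r=2$, then $\Pi$ is fully faithful.
\end{enumerate}
\end{theorem}

The known formula \eqref{eq:conj} is the case $\cF=\wedge^kF\taut$ of (ii). So, in every rank, it is a computation on $[X^d/\sym_d]$, just as it is for Hilbert schemes. For $r\ge3$ and $d\ge2$, the functor $\Pi$ is not full; see Section \ref{subsect:notfull}. For $r=2$, we can compose it with \eqref{eq:BKR}.

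\begin{cor}
If $r=2$, there is a fully faithful functor $\D(\Quot_d(E))\hookrightarrow\D(\IP(E)^{[d]})$ which, for every line bundle $L$ on $C$, sends $\wedge^\ell L\taut$ to $\wedge^\ell L(1)^{[d]}$.
\end{cor}

\begin{proof}
By \cite[Thm.\ 1.1]{Kr18}, the equivalence \eqref{eq:BKR} can be chosen so that $\wedge^\ell\bigl(\bigoplus_j\pr_j^*N\bigr)$ corresponds to $\wedge^\ell N^{[d]}$ for every line bundle $N$ on the surface. Now apply Theorem \ref{thm:mainPi}.
\end{proof}

\subsection*{Strategy of the Proofs}
Two ideas come from earlier work. If $C$ is replaced by a point, $E$-modules become modules over a twisted commutative algebra. Sam and Snowden \cite{SS} showed that the spectrum of that algebra is the union of all Grassmannians of $E$, and their rank stratification is the model for our filtration. Secondly, Krug \cite{Kr26} showed that box powers of universal families embed the derived categories of many moduli spaces into those of symmetric quotient stacks. Our proof of full faithfulness is a framed version of his. It uses Bridgeland's argument \cite{Bri} for the Bondal--Orlov criterion, and the fact that the diagonal of $\Quot_d$ is a zero locus, as in \cite{MN23}.

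The main new point is that we can determine the images. Increasing the length of a quotient by one means choosing a point of a $\IP^{r-1}$. The box powers of the new quotient are filtered by the number $j$ of factors in which the new point is used, and the $j$-th factor is twisted by $\reg(j)$. The dual Beilinson collection separates the twists $j=1,\dots,r$, while the factors with $j>r$ contain no narrow diagram. Hence, the Hecke functors can add a row of any length up to $r$, and this produces all simple modules.

The standard t-structure on $E$-modules then gives a t-structure on $\D(\Quot_d)$, whose existence forces $\cT$ to be tilting. Locally over $C^{(d)}$, the tilting property alone can also be extracted from the window categories in \cite{Tod}; what is new is the identification of the module category. Theorem \ref{thm:mainPi} follows by classical invariant theory, in the spirit of the use of skew Howe duality in \cite{CK}. We do not use \eqref{eq:conj} or \eqref{eq:Toda}.

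\subsection*{Structure of the Paper}
Section \ref{sect:basics} sets up the categories and functors. We prove full faithfulness in Section \ref{sect:ff}, and Theorems \ref{thm:mainsod} and \ref{thm:mainmonoidal} in Section \ref{sect:gen}. Section \ref{sect:single} contains the proof of Theorem \ref{thm:mainMcKay}, and Section \ref{sect:taut} that of Theorem \ref{thm:mainPi}. We close with two remarks in Section \ref{sect:rem}.

\subsection*{Notation and conventions}
We write $\D(X)=\D^b(\Coh(X))$ and $\D_G(X)=\D^b(\Coh_G(X))$. Tensor products and duals of complexes are derived. Projective bundles parametrise quotients. In a decomposition $\langle\mathsf A,\mathsf B\rangle$, we have $\Hom(\mathsf B,\mathsf A)=0$. In an infinite one, every object is generated by finitely many components. Symmetric and wedge powers of graded vector spaces are taken in the graded sense.

All quotient maps $C^n\to C^{(n)}$ are called $\pi$, and $\pi_*^{\sym_n}$ denotes the invariant push-forward. The irreducible representation of $\sym_n$ attached to $\lambda$ is $W_\lambda$, a single row giving the trivial one. The Schur functor is $S^\lambda$.

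\section{Basics on Quot Schemes and \texorpdfstring{$E$}{E}-Modules}\label{sect:basics}

\subsection{Punctual and nested Quot schemes}
Let $0\to\cK_d\to E\boxtimes\reg\to\cQ_d\to0$ be the universal sequence on $C\times\Quot_d$. The kernel is locally free of rank $r$. We have $F\taut=\pr_{2*}(\pr_1^*F\otimes\cQ_d)$, and we write $\cV=\cV_d:=\reg_C\taut$. The morphism $\mu$ is flat; see \cite[Cor.\ 6.3]{GS}.

For $U\subset C$ open, we set $\Quot_d(U):=\mu^{-1}(U^{(d)})$. We call $U$ \emph{small} if it is affine and the finitely many bundles on $C$ under consideration are trivial on it. The affine sets $U^{(n)}$ with $U$ small cover $C^{(n)}$. Over $\Quot_d(U)$, a trivialisation of $F$ identifies $F\taut$ with a direct sum of copies of $\cV$.

For $d\ge1$, the nested Quot scheme is the projective bundle
\[
p=(p_1,p_2)\colon Z=\IP(\cK_{d-1})\to C\times\Quot_{d-1}\,.
\]
It parametrises chains $K'\subset K\subset E$ of colengths $d$ and $d-1$, and $f\colon Z\to\Quot_d$ remembers $K'$. With $\gamma=(p_1,\id)\colon Z\to C\times Z$, there is an exact sequence of $Z$-flat sheaves
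\begin{equation}\label{eq:nested}
0\to\gamma_*\reg_p(1)\to f^*\cQ_d\to p_2^*\cQ_{d-1}\to0
\end{equation}
on $C\times Z$, whose second map commutes with the surjections from $E$; see \cite[Sect.\ 2]{MN23} and \cite[Sect.\ 4]{Kr23}. In particular,
\begin{equation}\label{eq:det}
f^*\det\cV_d\cong\reg_p(1)\otimes p_2^*\det\cV_{d-1}\,.
\end{equation}

\subsection{\texorpdfstring{$E$}{E}-modules and Young diagrams}
A \emph{symmetric sequence} is a sequence $M=(M_n)_{n\ge0}$ with $M_n\in\Coh_{\sym_n}(C^n)$. We call $n$ the \emph{level}. The product
\[
(M\odot M')_n:=\bigoplus_{a+b=n}\Ind_{\sym_a\times\sym_b}^{\sym_n}(M_a\boxtimes M'_b)
\]
is symmetric monoidal and exact in each variable. For $G\in\Coh(C)$, the free commutative algebra on $G$, placed in level one, is $\Sym(G)=(G^{\boxtimes n})_{n\geq 0}$. We write $\Lambda^k(G)$ for $G^{\boxtimes k}\otimes\sgn$, placed in level $k$.

An $E$-module is the same as a module over $\Sym(E)$. Letting $E$ act on $M\odot M'$ by the Leibniz rule makes $\M$ symmetric monoidal, with unit $\IC$ in level zero. We regard an equivariant sheaf on $C^n$ as an $E$-module concentrated in level $n$. For example, if $\delta_i\colon C\to C^i$ is the small diagonal and $A\in\Coh(C)$, we have the $E$-module $\delta_{i*}A$, on which $\sym_i$ acts trivially.

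The functors $M\mapsto M_\lambda=\Hom_{\sym_n}(W_\lambda,\pi_*M_n)$ are exact. We say that $\lambda$ \emph{occurs} in $M$ if $M_\lambda\neq0$.

\begin{lemma}\label{lem:LR}
We have $\M_{-1}\odot\M\subset\M_{-1}$, and $\M_a\odot\M_b\subset\M_{a+b}$ for $a,b\ge0$. If $\alpha$ occurs in $M$ and $\beta$ occurs in $M'$, then the diagram $\alpha\cup\beta$ formed by the rows of both occurs in $M\odot M'$.
\end{lemma}

\begin{proof}
Writing $\sigma$ for the addition of divisors, which is finite, we have
\[
(M\odot M')_\lambda\cong\bigoplus_{\alpha,\beta}\sigma_*(M_\alpha\boxtimes M'_\beta)^{\oplus c^\lambda_{\alpha\beta}}\,.
\]
The Littlewood--Richardson number $c_{\alpha\beta}^\lambda$ equals $1$ for $\lambda=\alpha\cup\beta$. It vanishes unless $\lambda$ contains $\alpha$ and $\beta$ and has at most as many rows as $\alpha\cup\beta$.
\end{proof}

Let $\D:=\D^b(\M)$, and let $\D_d\subset\D$ consist of the complexes with cohomology in $\M_d$. By \cite[Thm.\ 3.2]{Miy}, the bounded derived category of a Serre quotient is the corresponding Verdier quotient:
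\begin{equation}\label{eq:Miyachi}
\D/\D_d\cong\D^b(\M/\M_d)\,.
\end{equation}
We set $\bD:=\D/\D_{-1}$ and $\bD_d:=\D_d/\D_{-1}$. The product $\odot$, and the functors $(-)_\lambda$ for narrow $\lambda$, descend to $\bD$.

Let $\M^N\subset\M$ consist of the modules which vanish in levels above $N$, and let $\D^N:=\D^b(\M^N)$. Replacing all higher levels by zero gives a quotient $M\to M^{\le N}$. This truncation is an exact left adjoint of the inclusion, and it preserves $\M_{-1}$. So the adjunction passes to the derived categories and to their quotients, with invertible counit. Hence, writing $\D^N_{-1}=\D^N\cap\D_{-1}$, the functors
\begin{equation}\label{eq:incl}
\D^N\to\D\quad\text{and}\quad\D^N/\D^N_{-1}\to\bD\quad\text{are fully faithful.}
\end{equation}
A narrow diagram with at most $d$ rows has at most $rd$ boxes. Therefore,
\begin{equation}\label{eq:trunc}
M\to M^{\le N}\text{ is an isomorphism in $\bD$ if $M\in\D_d$ and $N\ge rd$.}
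\end{equation}

\subsection{Fourier--Mukai functors with values in \texorpdfstring{$E$}{E}-modules}\label{subsect:FM}
Let $T$ be a smooth projective variety. A \emph{family} $\cP$ of $E$-modules over $T$ is defined like an $E$-module, using $T$-flat equivariant coherent sheaves $\cP_n$ on $C^n\times T$. For families, $\boxtimes$, $\odot$, and $\Sym$ are formed relative to $T$. We get a left exact functor
\[
\Coh(T)\to\M^N\quad,\quad\cF\mapsto\bigl(\pr_{1*}(\cP_n\otimes\pr_2^*\cF)\bigr)_{n\le N}\,.
\]
By Serre vanishing, every coherent sheaf has a finite right resolution by coherent sheaves for which the higher direct images vanish in these finitely many levels. So there is a right derived functor $\FM_\cP\colon\D(T)\to\D^N$, which is the usual Fourier--Mukai transform in each level. A short exact sequence of families gives exact triangles. For a morphism $g\colon T'\to T$, the flatness of $\cP$ gives
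\begin{equation}\label{eq:basechange}
\FM_{g^*\cP}\cong\FM_\cP\circ Rg_*\,.
\end{equation}

The surjection $E\boxtimes\reg\to\cQ_d$ makes $\cP=\Sym(\cQ_d)$ a family over $\Quot_d$. For $N\ge rd$, we set
\[
\Phi_d^N:=\FM_{\Sym(\cQ_d)}\bigl((-)\otimes(\det\cV)^{-r}\bigr)\colon\D(\Quot_d)\to\D^N\,.
\]
The twist is only a convenient normalisation. The multiplicity sheaf $\cP_\lambda$ on $C^{(n)}\times\Quot_d$ is flat over $\Quot_d$, and its support is finite over $\Quot_d$. As $\pr_{2*}\cP_n\cong\cV^{\otimes n}$, we have
\begin{equation}\label{eq:Schur}
\pr_{2*}\cP_\lambda\cong S^\lambda\cV\,.
\end{equation}
So $\cP_\lambda=0$ if $\lambda$ has more than $d$ rows, and $\Phi_d^N$ takes values in $\D_d$. By \eqref{eq:trunc}, the induced functor
\[
\Phi_d\colon\D(\Quot_d)\to\bD_d\subset\bD
\]
is independent of $N$.

\section{Full faithfulness and semi-orthogonality}\label{sect:ff}

For $W\in\Coh_{\sym_n}(C^n)$ with $n\le N$, we have the free module $P(W):=(\Sym(E)\odot W)^{\le N}$. The functor $P$ is exact and left adjoint to the exact functor $M\mapsto M_n$. Hence,
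\begin{equation}\label{eq:free}
\Ext^*(P(W),M)\cong\Ext^*_{\sym_n}(W,M_n)\quad\text{for all $M\in\D^N$.}
\end{equation}

\begin{lemma}\label{lem:adjoints}
The functor $\Phi_d^N$ has a left and a right adjoint.
\end{lemma}

\begin{proof}
If $n$ is the lowest level of $M\in\M^N$, the kernel and cokernel of $P(M_n)\to M$ live in higher levels. So the free modules generate $\D^N$, and \eqref{eq:free} shows that $\Ext^*(M,M')$ is finite-dimensional for all $M,M'\in\D^N$. Every cohomological functor of finite type on the derived category of a smooth projective variety is representable \cite[Thm.\ 1.1]{BvdB}. This gives the right adjoint and, by duality, the left one.
\end{proof}

\begin{lemma}\label{lem:points}
Let $N\ge rd,re$, and let $q\in\Quot_d$ and $q'\in\Quot_e$ correspond to the quotients $Q=E/K$ and $Q'=E/K'$.
\begin{enumerate}
\item We have $\Ext^*(\Phi_d^N\reg_q,M)=0$ for every $M\in\D^N_{-1}$.
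\item We have
\[
\Ext^k(\Phi_d^N\reg_q,\Phi_e^N\reg_{q'})\cong\begin{cases}\wedge^k\Hom(K,Q')&\text{if $K\subset K'$,}\\0&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Phi_d^N\reg_q\cong\Sym(Q)^{\le N}$. The Koszul complex
\[
\dots\to P(\Lambda^2(K))\to P(\Lambda^1(K))\to P(\IC)\to\Sym(Q)^{\le N}\to0
\]
is a finite resolution, since in level $n$ it is the $n$-th box power of the resolution $K\to E$ of $Q$. By \eqref{eq:free}, we get a spectral sequence
\[
E_1^{k,j}=\Ext^j_{\sym_k}(\Lambda^k(K),M_k)\quad\Longrightarrow\quad\Ext^{k+j}(\Phi_d^N\reg_q,M)\,.
\]

For (i), we may assume that $M$ is a module. The $k$-th column is the cohomology of the sheaf $\pi_*^{\sym_k}\sHom(\Lambda^k(K),M_k)$. Over $U^{(k)}$ with $U$ small, this sheaf is $\Hom_{\sym_k}((\IC^r)^{\otimes k}\otimes\sgn,\pi_*M_k)$. It vanishes because $(\IC^r)^{\otimes k}\otimes\sgn$ only contains representations with narrow diagrams.

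For (ii), note that $\Ext^1(K,Q')=0$. By the K\"unneth formula, the spectral sequence is concentrated in the row $j=0$, with $E_1^{k,0}\cong\wedge^k\Hom(K,Q')$ for $k\le N$. These are all the non-zero wedge powers, as $\dim\Hom(K,Q')=re\le N$. Let $s$ be the composition $K\to E\to Q'$. The differential is the alternating sum of the insertions of $s$ as a new tensor factor, hence a non-zero multiple of $s\wedge(-)$. So the row is exact if $s\ne0$, and its differential is zero if $s=0$.
\end{proof}

\begin{prop}\label{prop:ff}
The functor $\Phi_d\colon\D(\Quot_d)\to\bD$ is fully faithful and has a right adjoint. For $d<e$, there are no non-zero morphisms from the image of $\Phi_d$ to the image of $\Phi_e$.
\end{prop}

\begin{proof}
We first show that $\Phi:=\Phi_d^N$ is fully faithful. For $d=0$, this is Lemma \ref{lem:points}(ii), so let $d\ge1$. Let $\Phi^L$ be the left adjoint, and $\cE:=\Phi^L\Phi\reg_q$. For two points of $\Quot_d$, the inclusion $K\subset K'$ means $q=q'$. So $\Ext^k(\cE,\reg_{q'})$ vanishes unless $q'=q$ and $0\le k\le rd=\dim\Quot_d$. This implies that $\cE$ is a sheaf supported at $q$; see \cite[Lem.\ 7.2]{Huy}. Furthermore, $\Hom(\cE,\reg_q)\cong\IC$ is spanned by the counit, which is therefore surjective. If $\cJ$ is its kernel, we get an exact sequence
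\[
0\to\Hom(\cJ,\reg_q)\to\Ext^1(\reg_q,\reg_q)\xrightarrow{\ \Phi\ }\Ext^1(\Phi\reg_q,\Phi\reg_q)\,.
\]
The last map is injective. Indeed, a non-zero class is represented by $\reg_T$ for a subscheme $T\cong\Spec\IC[\varepsilon]$ of $\Quot_d$ supported at $q$. The module $\Phi\reg_T$ is $\IC[\varepsilon]$ in level zero and the restriction $\cQ_T$ of $\cQ_d$ to $C\times T$ in level one. A splitting of $\Phi\reg_T\to\Phi\reg_q$ would send $1$ to a unit of $\IC[\varepsilon]$ which is annihilated by $K$. Then $K\to\cQ_T$ would be zero, so $\cQ_T$ would be the constant family of quotients, which it is not.

It follows that $\cJ=0$. Hence, $\Phi$ is bijective on all extension groups between skyscraper sheaves. As these form a spanning class and $\Phi$ has both adjoints, $\Phi$ is fully faithful; see \cite[Prop.\ 1.49 \& 3.17]{Huy}.

The two vanishing statements of Lemma \ref{lem:points} extend from skyscraper sheaves to all objects, by passing to adjoints and using the spanning property in one variable at a time. So the image of $\Phi_d^N$ has no non-zero morphisms to $\D_{-1}^N$, nor to the image of $\Phi_e^N$ for $d<e$ and $N\ge re$. The first of these facts, together with \eqref{eq:incl}, gives
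\[
\Hom_{\bD}(\Phi_d\cF,M)\cong\Hom_{\D^N}(\Phi_d^N\cF,M)\quad\text{for all $M\in\D^N$.}
\]
Every object of $\bD$ comes from $\D^N$ for $N\gg0$, so all the assertions follow.
\end{proof}

\section{Hecke functors and generation}\label{sect:gen}

\subsection{Adding a row}
The following computation of the functors \eqref{eq:Hecke} is the central step.

\begin{prop}\label{prop:Hecke}
Let $d\ge1$, $0\le k<r$, and $i:=r-k$. For $A\in\D(C)$ and $\cF\in\D(\Quot_{d-1})$, there is a natural morphism
\[
\delta_{i*}A[-k]\odot\Phi_{d-1}\cF\to\Phi_d\bigl(\sa_k(A)\cF\bigr)
\]
in $\bD$ whose cone lies in the image of $\Phi_{d-1}$.
\end{prop}

\begin{proof}
We take $N=rd$ and set
\[
\cE:=A\boxtimes\bigl(\cF\otimes(\det\cV_{d-1})^{-r}\bigr)\in\D(C\times\Quot_{d-1})\quad,\quad\cH:=\Omega_p^k(-i)\otimes p^*\cE\in\D(Z)\,.
\]
As $\wedge^k\cG\otimes\reg_p(-r)\cong\Omega^k_p(-i)$, the formulas \eqref{eq:det} and \eqref{eq:basechange} give
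\[
\Phi^N_d(\sa_k(A)\cF)\cong\FM_{\Sym(f^*\cQ_d)}(\cH)\,.
\]
We filter the algebra $\Sym(f^*\cQ_d)$ by the powers $\cI^j$ of the ideal generated by the subsheaf $\gamma_*\reg_p(1)$ of \eqref{eq:nested}. These are $E$-submodules. Since the terms of \eqref{eq:nested} are flat over $Z$, we have
\[
\cI^j/\cI^{j+1}\cong\bigl(\gamma_*\reg_p(1)\bigr)^{\boxtimes j}\odot\Sym(p_2^*\cQ_{d-1})\,,
\]
with $E$ acting on the second factor only. For $j\ge1$, the first factor is the push-forward of $\reg_p(j)$ along $(\delta_j\circ p_1,\id)\colon Z\to C^j\times Z$, with the trivial $\sym_j$-action. Thus,
\[
\cI^j/\cI^{j+1}\cong\reg_p(j)\otimes p^*\cP^j\,,
\]
where $\cP^j$ is the family $\delta_{j*}\reg_x\odot\Sym(Q)$, parametrised by $(x,Q)\in C\times\Quot_{d-1}$. By \eqref{eq:basechange}, the $j$-th factor contributes
\[
B_j:=\FM_{\cI^j/\cI^{j+1}}(\cH)\cong\FM_{\cP^j}\bigl(Rp_*\Omega_p^k(j-i)\otimes\cE\bigr)\,.
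\]

Let $j>r$. After push-forward to the symmetric power, each level of $B_j$ is induced from a complex on which $\sym_j$ acts trivially. By Pieri's rule, all diagrams which occur have at least $j$ columns. So $B_j\in\D_{-1}$.

Let $1\le j\le r$. Then $k-(r-1)\le j-i\le k$. In this range, Bott's formula for $\IP^{r-1}$-bundles says that $Rp_*\Omega_p^k(j-i)$ is $\reg[-k]$ for $j=i$, and zero otherwise. So $B_j=0$ for $j\ne i$, while
\[
B_i\cong\bigl(\delta_{i*}A[-k]\odot\Phi^N_{d-1}\cF\bigr)^{\le N}\,.
\]
In $\bD$, we can drop the truncation by Lemma \ref{lem:LR} and \eqref{eq:trunc}.

The filtration is finite in levels up to $N$. Hence, the natural maps $\FM_{\cI}(\cH)\leftarrow\FM_{\cI^i}(\cH)\to B_i$ are isomorphisms in $\bD$. The inclusion of $\cI$ now gives the asserted morphism. Its cone is $\FM_{\Sym(\cQ_{d-1})}(Rp_{2*}\cH)$, which lies in the image of $\Phi_{d-1}$.
\end{proof}

\subsection{The semi-orthogonal decomposition}
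Let $\mathsf T_d\subset\bD_d$ be the triangulated subcategory generated by the images of $\Phi_d,\dots,\Phi_0$. By Proposition \ref{prop:ff}, these form a semi-orthogonal sequence of right admissible subcategories. So $\mathsf T_d$ is right admissible, and in particular closed under direct summands.

\begin{lemma}\label{lem:finitelength}
Every $M\in\M_d$ such that all $M_n$ have finite support lies in $\mathsf T_d$.
\end{lemma}

\begin{proof}
The unit of $\odot$ lies in $\mathsf T_0$. By Proposition \ref{prop:Hecke}, we have $\delta_{i*}\reg_x\odot\mathsf T_{e-1}\subset\mathsf T_e$ for $1\le i\le r$, $x\in C$, and $e\ge1$. Hence, $\mathsf T_d$ contains the direct summands of all products
\begin{equation}\label{eq:products}
\delta_{i_1*}\reg_{x_1}\odot\dots\odot\delta_{i_e*}\reg_{x_e}\quad\text{with $e\le d$ and $1\le i_1,\dots,i_e\le r$.}
\end{equation}

We may assume that $M$ is simple. Then it is concentrated in one level, where it is induced from an irreducible representation of the stabiliser of a point. This means that
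\[
M\cong\bigodot_{x}W_{\lambda(x)}\otimes\reg_{(x,\dots,x)}
\]
for finitely many distinct points $x\in C$ and diagrams $\lambda(x)$. If some $\lambda(x)$ is not narrow, then $M\in\M_{-1}$ by Lemma \ref{lem:LR}, so $M$ is zero in $\bD$. Otherwise, the union of the $\lambda(x)$ is narrow and occurs in $M$. So the $\lambda(x)$ have at most $d$ rows in total. Every $W_\lambda$ is a summand of the representation induced from the trivial representation of $\sym_{\lambda_1}\times\sym_{\lambda_2}\times\cdots$. Thus, $M$ is a summand of a product \eqref{eq:products} with one factor for each row.
\end{proof}

\begin{theorem}\label{thm:sod}
For every $d\ge0$, we have $\bD_d=\langle\Phi_d\D(\Quot_d),\dots,\Phi_0\D(\Quot_0)\rangle$. In particular, $\Phi_d$ induces an equivalence
\begin{equation}\label{eq:quotient}
\D(\Quot_d)\cong\D_d/\D_{d-1}\,.
\end{equation}
\end{theorem}

\begin{proof}
Since $\mathsf T_d$ is right admissible, it suffices to show that every non-zero $M\in\bD_d$ receives a non-zero morphism from an object of $\mathsf T_d$. Choose a narrow $\lambda$ with $M_\lambda\ne0$ whose number $n$ of boxes is maximal. Then $M\cong M^{\le n}$ in $\bD$. So we may assume that the complex $M$ vanishes in levels above $n$, which makes $M_n$ a subcomplex of $E$-modules.

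Let $\iota\colon\{y\}\hookrightarrow C^{(n)}$ be a point in the support of $M_\lambda$. The dual of $\reg\to\reg_y$ gives a morphism
\[
u\colon W:=M_n\otimes L\pi^*(\reg_y^\vee)\to M_n\to M\,.
\]
We have $W_\nu\cong M_\nu\otimes\reg_y^\vee$ for every $\nu$ with $n$ boxes. Hence, $W$ lies in $\D_d$, and its cohomology has finite support. By Lemma \ref{lem:finitelength}, $W\in\mathsf T_d$. Under the adjunctions
\[
\Hom(M_\lambda\otimes\reg_y^\vee,M_\lambda)\cong\Hom(M_\lambda,M_\lambda\otimes\reg_y)\cong\Hom(L\iota^*M_\lambda,L\iota^*M_\lambda)\,,
\]
the morphism $u_\lambda$ corresponds to the identity of $L\iota^*M_\lambda\ne0$. As $(-)_\lambda$ is defined on $\bD$, the morphism $u$ is non-zero in $\bD$.
\end{proof}

Since $\bD$ is the union of the $\bD_d$, Theorem \ref{thm:mainsod} follows by \eqref{eq:Miyachi}.

\subsection{The monoidal structure}

\begin{theorem}\label{thm:monoidal}
The product $\odot$ induces a graded symmetric monoidal structure $\star$ on $\bigoplus_d\D(\Quot_d)$, exact in each variable, with the following properties.
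\begin{enumerate}
\item If $q=[E\to Q]$ and $q'=[E\to Q']$ are such that $q''=[E\to Q\oplus Q']$ is surjective, then $\reg_q\star\reg_{q'}\cong\reg_{q''}$.
\item We have $\sa_k(A)\cong\bigl(\Omega^k_p(k)\otimes p^*A\bigr)\star(-)$, where $p\colon\Quot_1=\IP(E)\to C$ is the projection.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:LR}, $\odot$ descends to functors $\D_a/\D_{a-1}\times\D_b/\D_{b-1}\to\D_{a+b}/\D_{a+b-1}$, and so do its unit, associativity, and symmetry constraints. We transport them along \eqref{eq:quotient}. Part (i) follows from $\Sym(Q)\odot\Sym(Q')\cong\Sym(Q\oplus Q')$. By Proposition \ref{prop:Hecke}, the functor $\sa_k(A)$ corresponds to the product with $\delta_{(r-k)*}A[-k]$. The case $d=1$ of the same proposition identifies this object with $\Phi_1(\Omega_p^k(k)\otimes p^*A)$ in $\D_1/\D_0$.
\end{proof}

\section{The correspondence for a single Quot scheme}\label{sect:single}

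Fix $d\ge1$ and a vector bundle $F$ of rank $r-1$ on $C$. We set
\[
\cT:=\bigoplus_{k\ge0}\wedge^kF\taut\quad,\quad\cA:=\mu_*\sEnd(\cT)\quad,\quad\Theta:=R\mu_*\sHom(\cT,-)\,.
\]
By \eqref{eq:Miyachi}, $\D_d/\D_{d-1}$ is the full subcategory of $\D^b(\M/\M_{d-1})$ of complexes with cohomology in $\M_d/\M_{d-1}$. So \eqref{eq:quotient} gives a bounded t-structure $({}^t\D^{\le0},{}^t\D^{\ge0})$ on $\D(\Quot_d)$ with heart $\M_d/\M_{d-1}$. We denote its cohomology functors by ${}^t\cH^i$.

\begin{lemma}\label{lem:tstructure}
For $\cF\in\D(\Quot_d)$, we have ${}^t\cH^i(\cF)=0$ if and only if $\cH^i(\Theta\cF)=0$.
\end{lemma}

\begin{proof}
By definition, ${}^t\cH^i(\cF)=0$ if and only if $\cH^i(\Phi_d\cF)_\lambda=0$ for all narrow $\lambda$ with exactly $d$ rows. Let $\lambda$ be such a diagram, with $n$ boxes, and consider the sheaf $\cP_\lambda$ of \eqref{eq:Schur}. The stalk at $\sum n_xx\in C^{(n)}$ of its fibre over $[E\twoheadrightarrow Q]$ is the part of multidegree $(n_x)$ of $S^\lambda(\bigoplus_xQ_x)$. Since $\lambda$ has $d$ rows, this Schur functor is the tensor product of $\det(\bigoplus_xQ_x)$ and another polynomial functor. So the stalk vanishes unless $\{x\mid n_x>0\}=\supp Q$.

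It follows that, for $U\subset C$ small, the open sets $U^{(n)}\times\Quot_d$ and $C^{(n)}\times\Quot_d(U)$ have the same intersection with $\supp\cP_\lambda$. Together with \eqref{eq:Schur}, this gives
\[
\Ho^i\bigl(U^{(n)},(\Phi_d\cF)_\lambda\bigr)\cong\Ho^i\bigl(\Quot_d(U),S^\lambda\cV\otimes(\det\cV)^{-r}\otimes\cF\bigr)\cong\Ext^i_{\Quot_d(U)}(S^\nu\cV,\cF)\,,
\]
where $\nu=(r-\lambda_d,\dots,r-\lambda_1)$. As $\lambda$ varies, $\nu$ runs through all diagrams with at most $d$ rows and at most $r-1$ columns. By the Cauchy formula, the restriction $\wedge^\bullet(\cV\otimes\IC^{r-1})$ of $\cT$ to $\Quot_d(U)$ is a direct sum of exactly these $S^\nu\cV$, each with positive multiplicity. Letting $U$ vary gives the assertion.
\end{proof}

We write $\Coh(\cA)$ for the category of coherent right $\cA$-modules.

\begin{theorem}\label{thm:McKay}
\begin{enumerate}
\item We have $R^i\mu_*\sEnd(\cT)=0$ for $i>0$, and $\cA$ is locally free.
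\item The functor $\Theta\colon\D(\Quot_d)\to\D^b(\Coh(\cA))$ is an equivalence.
\item We have $\Coh(\cA)\cong\M_d/\M_{d-1}$. In particular, $\D(\Quot_d)\cong\D^b(\M_d/\M_{d-1})$.
\item For $y\in C^{(d)}$, the restriction of $\cT$ induces an equivalence between $\D(\mu^{-1}(y))$ and the bounded derived category of finite-dimensional modules over the fibre $\cA(y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\cF\in{}^t\D^{\ge1}$, Lemma \ref{lem:tstructure} gives $\Hom(\cT,\cF)\cong\Ho^0(C^{(d)},\Theta\cF)=0$. So $\cT$ lies in the left orthogonal of ${}^t\D^{\ge1}$, which is ${}^t\D^{\le0}$. By the lemma again, $\Theta\cT$ has no cohomology in positive degrees. As $\mu$ is flat, cohomology and base change shows that $\cA$ is locally free and that its formation commutes with restriction to fibres. This proves (i).

We claim that $\Theta\cF\ne0$ for every non-zero $\cF\in\D^-(\Coh(\Quot_d))$. Assume that $\Theta\cF=0$ and that the top cohomology sheaf of $\cF$ is in degree zero. The standard truncation $\cF':=\tau^{\ge-rd}\cF$ is bounded and has a non-zero morphism to some $\reg_q$. Since $\Theta$ raises degrees by at most $rd$, the complex $\Theta\cF'\cong\Theta(\tau^{<-rd}\cF)[1]$ is concentrated in negative degrees. Lemma \ref{lem:tstructure} gives $\cF'\in{}^t\D^{\le-1}$ and $\reg_q\in{}^t\D^{\ge0}$, a contradiction.

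Now, (ii) follows by the usual tilting argument; compare \cite[Sect.\ 3]{TU}. On bounded above complexes, $\Theta$ has the left adjoint $\mu^{-1}(-)\otimes_{\mu^{-1}\cA}\cT$. By (i) and the projection formula, the unit is invertible on the modules $\cE\otimes\cA$ with $\cE$ a vector bundle on $C^{(d)}$. Every complex has a left resolution by such modules, and $\Theta$ has finite cohomological dimension, so the unit is always invertible. The cone of the counit is then annihilated by $\Theta$, so it vanishes by the claim. Thus, $\Theta$ is an equivalence on bounded above complexes. It preserves boundedness. Conversely, if $\Theta\cF$ is bounded, then $\Theta$ sends $\tau^{\le-m}\cF\to\cF$ to zero for $m\gg0$, for degree reasons. So this morphism is zero, and $\cF$ is bounded.

By Lemma \ref{lem:tstructure}, $\Theta$ identifies our t-structure with the standard one on $\D^b(\Coh(\cA))$. Comparing the hearts gives (iii).

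By base change, the restriction of $\cT$ to $\mu^{-1}(y)$ has endomorphism algebra $\cA(y)$ and no higher self-extensions. The claim, applied to push-forwards from the fibre, shows that no non-zero bounded above complex is right orthogonal to it. So the proof of (ii) also gives (iv).
\end{proof}

\section{Tautological bundles and powers of the projective bundle}\label{sect:taut}

From now on, let $r\ge2$. We use the notation $p\colon X=\IP(E)\to C$, $\varrho$, and $\sC(G)$ from the introduction.

\subsection{Morphisms between wedge powers}
In this subsection, $F$ and $G$ are arbitrary vector bundles on $C$. Let $U=\Spec R\subset C$ be small. Over $\Quot_d(U)$, an element $\varphi\in\Hom_U(F,G)$ induces a map $F\taut\to G\taut$, and $s\in\Ho^0(U,E\otimes G)$ induces a section of $G\taut$. So, for $k\le\ell$, we have maps $\wedge^kF\taut\to\wedge^\ell G\taut$ given by
\begin{equation}\label{eq:generators}
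v_1\wedge\dots\wedge v_k\mapsto\sum_{\sigma\in\sym_k}s_1\wedge\dots\wedge s_{\ell-k}\wedge\varphi_{\sigma(1)}v_1\wedge\dots\wedge\varphi_{\sigma(k)}v_k\,.
\end{equation}

\begin{lemma}\label{lem:FFT}
The maps \eqref{eq:generators} generate $\Hom_{\Quot_d(U)}(\wedge^kF\taut,\wedge^\ell G\taut)$ as a module over $\reg(U^{(d)})$. For $k>\ell$, this module is zero.
\end{lemma}

\begin{proof}
Let $V=\IC^d$, and let $\mathsf{Rep}$ be the affine scheme of $R$-module structures on $V$. It is smooth of dimension $d^2$, since modules of finite length satisfy $\Ext^2_R(V,V)=0$ and $\dim\Ext^1_R(V,V)=\dim\End_R(V)$. Let $Y^\circ\subset Y:=\mathsf{Rep}\times V^r$ be the open set where the $r$ vectors generate the module. After trivialising $E$, this is the frame bundle of $\cV$ over $\Quot_d(U)$.

The complement of $Y^\circ$ has codimension at least two. Indeed, for a cyclic module, the tuples which do not generate have codimension $r\ge2$ in $V^r$. The modules which are supported in $m$ points and have given Jordan types form a locus of dimension $m+d^2-\dim\End_R(V)$ in $\mathsf{Rep}$. If they are not cyclic, then $\dim\End_R(V)\ge m+3$. Consequently,
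\[
\Hom_{\Quot_d(U)}(\cV^{\otimes k},\cV^{\otimes\ell})\cong\bigl(\reg(Y)\otimes\Hom(V^{\otimes k},V^{\otimes\ell})\bigr)^{\GL(V)}\,.
\]
A choice of generators of $R$ embeds $Y$ as a closed subscheme of a sum of copies of $\End(V)$ and $V$. All invariants lift to this vector space. By the first fundamental theorem for $\GL(V)$, they are linear combinations of complete contractions; see \cite{Pro}. Such a contraction is a product of traces of elements of $R$, which are functions on $U^{(d)}$, and of a map
\begin{equation}\label{eq:contractions}
v_1\otimes\dots\otimes v_k\mapsto\sigma(e_1\otimes\dots\otimes e_{\ell-k}\otimes a_1v_1\otimes\dots\otimes a_kv_k)
\end{equation}
with $e_j\in\Ho^0(U,E)$, $a_j\in R$, and $\sigma\in\sym_\ell$. There are none for $k>\ell$. As $F$ and $G$ are trivial on $U$, the maps $(F\taut)^{\otimes k}\to(G\taut)^{\otimes\ell}$ are generated by the same expressions with $s_j$ and $\varphi_j$ in place of $e_j$ and $a_j$. Antisymmetrising the source and the target turns these into scalar multiples of the maps \eqref{eq:generators}.
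\end{proof}

Over the open set of reduced divisors in $C^{(d)}$, the Quot scheme is the free quotient of $X^d$ by $\sym_d$, and $G\taut$ is the descent of $\sC(G)$. Hence, the torsion-free sheaves
\[
\cN_{k,\ell}(F,G):=\mu_*\sHom(\wedge^kF\taut,\wedge^\ell G\taut)\quad,\quad\cN'_{k,\ell}(F,G):=\varrho_*^{\sym_d}\sHom(\wedge^k\sC(F),\wedge^\ell\sC(G))
\]
agree over this open set, compatibly with composition.

\begin{lemma}\label{lem:compare}
We have $\cN_{k,\ell}(F,G)\subset\cN'_{k,\ell}(F,G)$. If $F$ has rank less than $r$, then the higher direct images of $\sHom(\wedge^k\sC(F),\wedge^\ell\sC(G))$ along $\varrho$ vanish. If, in addition, $G=L$ is a line bundle, the inclusion is an equality.
\end{lemma}

\begin{proof}
Formula \eqref{eq:generators} also defines equivariant maps $\wedge^k\sC(F)\to\wedge^\ell\sC(G)$ on all of $\varrho^{-1}(U^{(d)})$. So the inclusion follows from Lemma \ref{lem:FFT}.

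Let $F$ have rank less than $r$. The Hom bundle on $X^d$ is a direct sum of box products of the bundles $p^*\sHom(\wedge^aF,\wedge^bG)\otimes\reg_X(b-a)$ with $b-a>-r$. These have no higher direct images along $p$, and their direct image vanishes if $a>b$. For $G=L$, only the pairs $(a,b)=(1,1),(0,1),(0,0)$ contribute. So the push-forward to $C^d$ is zero unless $k\le\ell\le d$, in which case it is
\begin{equation}\label{eq:induced}
\Ind_{\sym_k\times\sym_{\ell-k}\times\sym_{d-\ell}}^{\sym_d}\Bigl(\sHom(F,L)^{\boxtimes k}\boxtimes\Lambda^{\ell-k}(E\otimes L)\boxtimes\reg_C^{\boxtimes d-\ell}\Bigr)\,.
\end{equation}
Hence, the sections of $\cN'_{k,\ell}(F,L)$ over $U^{(d)}$ are
\[
S^k\Hom_U(F,L)\otimes\wedge^{\ell-k}\Ho^0(U,E\otimes L)\otimes S^{d-\ell}R\,,
\]
where all operations are over $\IC$. The map \eqref{eq:generators} corresponds to a non-zero multiple of $\varphi_1\cdots\varphi_k\otimes s_1\wedge\dots\wedge s_{\ell-k}\otimes1$. These elements span the subspace of tensors with last factor $1$, which is stable under $\reg(U^{(k)}\times U^{(\ell-k)})$. This ring and $\reg(U^{(d)})$ together generate $\reg(U^{(k)}\times U^{(\ell-k)}\times U^{(d-\ell)})$. Indeed, the functions on a symmetric power are generated by the sums $\sum_ja(x_j)$ with $a\in R$, and the sum over the last group of variables is the total sum minus the other two. So the maps \eqref{eq:generators} generate all sections.
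\end{proof}

\subsection{The comparison functor}
Let $F$ again have rank $r-1$. We set $\cT':=\wedge^\bullet\sC(F)$ and $\cB:=\varrho_*^{\sym_d}\sEnd(\cT')$.

\begin{prop}\label{prop:algebra}
The algebra $\cA$ is a subalgebra of $\cB$, with equality if $r=2$. For $U$ small, $\cA(U^{(d)})$ is generated over $\reg(U^{(d)})$ by the derivations induced by $\End_U(F)$ and the wedge products with elements of $\Ho^0(U,E\otimes F)$.
\end{prop}

\begin{proof}
The first assertion is contained in Lemma \ref{lem:compare}. The listed operators belong to $\cA(U^{(d)})$, and we need to express the maps \eqref{eq:generators} by them. The projection onto $\wedge^k$ is a polynomial in the derivation induced by $\id_F$. On $\wedge^k$, the map \eqref{eq:generators} is the action of a symmetric tensor in $\End_U(F)^{\otimes k}$, followed by wedge products. The symmetric tensors are spanned by the $\varphi^{\otimes k}$. By Newton's identities, the action of $\varphi^{\otimes k}$ is a polynomial in the derivations induced by $\varphi,\varphi^2,\dots,\varphi^k$.
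\end{proof}

So $\cT'$ is an equivariant left $\varrho^{-1}\cA$-module, and we define
\[
\Pi\colon\D(\Quot_d)\to\D_{\sym_d}(X^d)\quad,\quad\Pi(\cF):=\varrho^{-1}(\Theta\cF)\otimes_{\varrho^{-1}\cA}\cT'\,.
\]
This complex is bounded. Indeed, by Theorem \ref{thm:McKay}(ii) and the smoothness of $\Quot_d$, a coherent $\cA$-module has only finitely many non-zero extension groups into each of the finitely many simple modules supported at a given point. So it locally has finite projective dimension.

\begin{theorem}\label{thm:Pi}
The functor $\Pi$ has the properties \textup{(i)--(iii)} of Theorem \ref{thm:mainPi}.
\end{theorem}

\begin{proof}
We identify $\D(\Quot_d)$ with $\D^b(\Coh(\cA))$. Then the right adjoint of $\Pi$ is $R\varrho_*^{\sym_d}\sHom(\cT',-)$.

Let $G$ have rank less than $r$. Over a small $U$, we can write $G$ as a direct summand of $F$. This gives an idempotent $\epsilon\in\cA(U^{(d)})$ with $\epsilon\cT=\wedge^\ell G\taut$ and $\epsilon\cT'=\wedge^\ell\sC(G)$. So $\Theta(\wedge^\ell G\taut)$ is the module $\cN:=\bigoplus_k\cN_{k,\ell}(F,G)$, which equals $\epsilon\cA$ over $U^{(d)}$. The inclusion of $\cN$ into $\cN':=\bigoplus_k\cN'_{k,\ell}(F,G)$ gives a globally defined evaluation map $\Pi(\wedge^\ell G\taut)\to\wedge^\ell\sC(G)$. Locally, it is the isomorphism $\epsilon\cA\otimes_\cA\cT'\cong\epsilon\cT'$. This proves (i).

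By the vanishing in Lemma \ref{lem:compare}, the unit of adjunction at $\wedge^\ell G\taut$ is the inclusion $\cN\subset\cN'$. It is an isomorphism if $G$ is a line bundle, which proves (ii). If $r=2$, the unit at $\cA$ is the isomorphism $\cA=\cB$. The unit commutes with restriction to open subsets of $C^{(d)}$, and every object is locally a bounded complex of projective modules. So the unit is always invertible, which proves (iii).
\end{proof}

Taking the invariant cohomology of \eqref{eq:induced}, we recover \eqref{eq:conj} from (i) and (ii), for every vector bundle $F$ of rank less than $r$.

\section{Further remarks}\label{sect:rem}

\subsection{The comparison functor in higher rank}\label{subsect:notfull}
Let $r\ge3$ and $d\ge2$. The bundle $S^2\cV$ is a summand of $\wedge^2(\reg_C^{\oplus2})\taut$, and $\Pi$ sends it to
\[
S^2\sC(\reg_C)\cong\bigoplus_j\pr_j^*\reg_X(2)\ \oplus\ \bigoplus_{i<j}\pr_i^*\reg_X(1)\otimes\pr_j^*\reg_X(1)\,.
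\]
By \eqref{eq:contractions}, the image of any endomorphism of $S^2\cV$ acts by a scalar on the fibre over a point $(z,\dots,z)\in X^d$. The projection onto the first sum does not, so $\Pi$ is not full. This is the reason why the correspondence in arbitrary rank uses $E$-modules and not $[X^d/\sym_d]$.

\subsection{Finer semi-orthogonal decompositions}
A narrow diagram with exactly $d$ rows is determined by the numbers $d_i$ of its rows of length $i$, for $i=1,\dots,r$. So these diagrams are in bijection with the components of \eqref{eq:Toda}. The same product $C^{(d_1)}\times\dots\times C^{(d_r)}$ is attached to the diagram in the semi-orthogonal decomposition of $\D_{\sym_n}(C^n)$ of Polishchuk and Van den Bergh \cite{PvdB}, where $n=\sum_i i\,d_i$. We expect that \eqref{eq:quotient} matches the two decompositions up to mutations and twists, but we have not compared the functors.

\begin{thebibliography}{BvdB}

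\bibitem[BKR]{BKR} T. Bridgeland, A. King, and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Bri]{Bri} T. Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull. London Math. Soc. 31 (1999).

\bibitem[BvdB]{BvdB} A. Bondal and M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem[CK]{CK} S. Cautis and J. Kamnitzer, \emph{Quantum K-theoretic geometric Satake: the $SL_n$ case}, Compos. Math. 154 (2018).

\bibitem[GLS]{GLS} A. Gautam, F. Lin, and S. Sinha, \emph{A Borel--Weil--Bott theorem for Quot schemes on $\IP^1$}, arXiv:2511.03519.

\bibitem[GS]{GS} C. Gangopadhyay and R. Sebastian, \emph{Fundamental group schemes of some Quot schemes on a smooth projective curve}, J. Algebra 562 (2020).

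\bibitem[Hai]{Hai} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Huy]{Huy} D. Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[Kr18]{Kr18} A. Krug, \emph{Remarks on the derived McKay correspondence for Hilbert schemes of points and tautological bundles}, Math. Ann. 371 (2018).

\bibitem[Kr19]{Kr19} A. Krug, \emph{$\IP$-functor versions of the Nakajima operators}, Algebr. Geom. 6 (2019).

\bibitem[Kr23]{Kr23} A. Krug, \emph{Extension groups of tautological bundles on punctual Quot schemes of curves}, arXiv:2305.17124.

\bibitem[Kr26]{Kr26} A. Krug, \emph{Embeddings of derived categories of moduli spaces into symmetric powers}, arXiv:2610.10708.

\bibitem[Miy]{Miy} J. Miyachi, \emph{Localization of triangulated categories and derived categories}, J. Algebra 141 (1991).

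\bibitem[MN23]{MN23} A. Marian and A. Negu\c{t}, \emph{The cohomology of the Quot scheme on a smooth curve as a Yangian representation}, arXiv:2307.13671.

\bibitem[MN24]{MN24} A. Marian and A. Negu\c{t}, \emph{Derived categories of Quot schemes on smooth curves and tautological bundles}, arXiv:2411.08695.

\bibitem[MOS]{MOS} A. Marian, D. Oprea, and S. V Sam, \emph{On the cohomology of tautological bundles over Quot schemes of curves}, arXiv:2211.03901.

\bibitem[OS]{OS} D. Oprea and S. Sinha, \emph{Euler characteristics of tautological bundles over Quot schemes of curves}, arXiv:2207.01675.

\bibitem[Pro]{Pro} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[PvdB]{PvdB} A. Polishchuk and M. Van den Bergh, \emph{Semiorthogonal decompositions of the categories of equivariant coherent sheaves for some reflection groups}, J. Eur. Math. Soc. 21 (2019).

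\bibitem[Sca]{Sca} L. Scala, \emph{Cohomology of the Hilbert scheme of points on a surface with values in representations of tautological bundles}, Duke Math. J. 150 (2009).

\bibitem[SS]{SS} S. V Sam and A. Snowden, \emph{GL-equivariant modules over polynomial rings in infinitely many variables. II}, Forum Math. Sigma 7 (2019).

\bibitem[Tod]{Tod} Y. Toda, \emph{Derived categories of Quot schemes of zero-dimensional quotients on curves}, arXiv:2207.09687.

\bibitem[TU]{TU} Y. Toda and H. Uehara, \emph{Tilting generators via ample line bundles}, Adv. Math. 223 (2010).

\end{thebibliography}

\end{document}
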